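\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Le}{\mathrm{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title[The full range for an entangled quadrilinear form]{The full range of $\Le^p$ estimates for a singular entangled quadrilinear form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B15; Secondary 42B20.}

\begin{abstract}
The singular integral form associated with a four-cycle is known to be bounded when all four Lebesgue exponents exceed $2$. We determine all exponents for which it is bounded: they are the H\"older tuples in which no two neighbouring exponents are infinite. We also find the exact range for the dual trilinear operator, including quasi-Banach targets, and prove sparse bounds which are optimal up to the boundary. In particular, the twisted paraproduct maps $\Le^p\times\Le^q$ to $\Le^{pq/(p+q)}$ for all $1<p,q<\infty$, which settles the case left open by Kova\v{c}. The proof uses a Bellman function built from the resolvent of a normalized matrix.
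\end{abstract}

\maketitle

\section{Introduction}

Place four Schwartz functions on $\R^2$ on the edges of a cycle with vertices $x,y,x',y'$ and form the product
\[
\boldsymbol{F}(x,x',y,y'):=F_1(x,y)F_2(x',y)F_3(x',y')F_4(x,y').
\]
By a \emph{symbol} we mean a function $m\in C^{60}(\R^2\setminus\{0\})$ with
\begin{equation}\label{symbol}
|\partial^\gamma m(\zeta)|\leq |\zeta|^{-|\gamma|}\qquad\text{for }|\gamma|\leq 60.
\end{equation}
We have not tried to lower the number $60$. We study the form\footnote{We write $\widehat f(\omega)=\int f(\tau)e^{-2\pi i\tau\cdot\omega}d\tau$. The notation $A\lesssim B$ means $A\leq CB$ with $C$ absolute, and subscripts list further parameters on which $C$ may depend. Indices of the four functions and their exponents are read modulo $4$.}
\[
\Lambda(F_1,F_2,F_3,F_4):=\int_{\R^2}\widehat{\boldsymbol{F}}(\xi,-\xi,\eta,-\eta)\,m(\xi,\eta)\,d\xi d\eta ,
\]
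which is formally the integral of $\boldsymbol{F}$ against a Calder\'on-Zygmund kernel evaluated at $(x'-x,y'-y)$. Our main result describes its Lebesgue space bounds completely.

\begin{theorem}\label{thm:form}
Let $1\leq p_1,p_2,p_3,p_4\leq\infty$. The estimate
\begin{equation}\label{formest}
|\Lambda(F_1,F_2,F_3,F_4)|\lesssim_{(p_j)}\prod_{j=1}^4\|F_j\|_{\Le^{p_j}(\R^2)}
\end{equation}
holds for all symbols if and only if
\[
\sum_{j=1}^4\frac1{p_j}=1\qquad\text{and}\qquad \frac1{p_j}+\frac1{p_{j+1}}<1\quad\text{for }j=1,2,3,4.
\]
In particular, it holds for every H\"older tuple with $1<p_j<\infty$.
\end{theorem}

With $\zeta_j=(\xi_j,\eta_j)$, we have $\Lambda(F_1,F_2,F_3,F_4)=\int T(F_1,F_2,F_3)F_4$, where
\begin{equation}\label{operator}
T(F_1,F_2,F_3)(z):=\int_{\R^6}m(-\xi_2-\xi_3,\eta_1+\eta_2)\prod_{j=1}^3\widehat{F_j}(\zeta_j)e^{2\pi iz\cdot\zeta_j}\,d\zeta_1d\zeta_2d\zeta_3 .
\end{equation}
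Theorem \ref{thm:form} is the case $p\geq1$ of the next statement.

\begin{theorem}\label{thm:op}
Let $1\leq p_1,p_2,p_3\leq\infty$ and $0<p\leq\infty$. The estimate
\begin{equation}\label{opest}
\|T(F_1,F_2,F_3)\|_{\Le^p(\R^2)}\lesssim_{(p_j)}\prod_{j=1}^3\|F_j\|_{\Le^{p_j}(\R^2)}
\end{equation}
holds for all symbols if and only if
\begin{equation}\label{oprange}
\frac1p=\frac1{p_1}+\frac1{p_2}+\frac1{p_3},\qquad 0<\frac1{p_1}+\frac1{p_2}<1,\qquad 0<\frac1{p_2}+\frac1{p_3}<1.
\end{equation}
\end{theorem}

Setting $F_2=1$, that is, $\widehat{F_2}=\delta_0$ in \eqref{operator}, gives the \emph{twisted paraproduct}.

\begin{corollary}\label{cor:tp}
If $1<p_1,p_3<\infty$ and $1/p=1/p_1+1/p_3$, then
\[
\|T(F_1,1,F_3)\|_{\Le^p(\R^2)}\lesssim_{p_1,p_3}\|F_1\|_{\Le^{p_1}(\R^2)}\|F_3\|_{\Le^{p_3}(\R^2)}.
\]
\end{corollary}

All the positive results come from one inequality. For squares $Q$ with sides parallel to the axes put $\langle F\rangle_{r,Q}:=(|Q|^{-1}\int_Q|F|^r)^{1/r}$, and for $r=(r_1,\dots,r_k)$ let
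\[
\M_r(F_1,\dots,F_k)(z):=\sup_{Q\ni z}\prod_{j=1}^k\langle F_j\rangle_{r_j,Q}.
\]

\begin{theorem}\label{thm:sparse}
Let $1<r_1,r_2,r_3,r_4<\infty$ satisfy
\begin{equation}\label{rrange}
\frac1{r_j}+\frac1{r_{j+1}}<1\qquad\text{for }j=1,2,3,4.
\end{equation}
Then
\begin{equation}\label{sparse}
|\Lambda(F_1,F_2,F_3,F_4)|\lesssim_r\|\M_r(F_1,F_2,F_3,F_4)\|_{\Le^1(\R^2)}.
\end{equation}
If one of the sums in \eqref{rrange} exceeds $1$, then \eqref{sparse} fails for some symbol.
\end{theorem}

Inequality \eqref{sparse} is one of the equivalent ways to state a sparse bound, see \cite{cdo}.

The twisted paraproduct is the degenerate case left untreated by Demeter and Thiele \cite{dt} in their work on the two-dimensional bilinear Hilbert transform. Kova\v{c} \cite{kovac:tp} proved Corollary \ref{cor:tp} for $p<2$, with the help of the fiber-wise Calder\'on-Zygmund decomposition of Bernicot \cite{bernicot}. He also gave counterexamples for $p_1=\infty$ and for $p_3=\infty$. The case $p\geq2$ remained open; it is recorded as an open problem in the recent paper of Lin and Slav\'ikov\'a \cite{ls}.

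The dyadic model of $\Lambda$ was bounded by Kova\v{c} \cite{kovac:tp,kovac:bf}. For $\Lambda$ itself, Durcik proved \eqref{formest} first for $p_1=\dots=p_4=4$ in \cite{durcik:4}, and then for H\"older tuples with $2<p_j\leq\infty$ in \cite{durcik:p}. Durcik, Slav\'ikov\'a and Thiele \cite{dst} obtained sparse bounds for a larger class of forms with cubical structure. For $\Lambda$ their bounds involve $\Le^2$ averages and give the same range. To our knowledge, \eqref{formest} was not known for general symbols at any tuple with some $p_j\leq2$. Kova\v{c} and Thiele \cite{kt} noted that the available techniques do not reach the optimal range of entangled forms.

The threshold $2$ comes from repeated use of the Cauchy-Schwarz inequality, which ends with a Schatten $4$-norm of each function. Instead, we treat $F_1,F_3$ as functions which are barely better than integrable, and $F_2,F_4$ as bounded. Dividing $F_1$ by the square roots of the row and column averages of a majorant turns it into a matrix $A$ of operator norm at most $1/2$. The opposite normalization turns $F_2$ into a Hilbert-Schmidt matrix $B$. The main part of our Bellman function is $\tr\big(B(1-sA^TA)^{-1}B^T\big)$. After lower order corrections, the chief ones being entropies, it is convex in the weights of either variable. Its second derivative controls the quantity we need only with the resolvent inserted, and we remove the resolvent by polynomial extrapolation to $s=0$. The total loss is a power of the logarithm of the size of $F_1$ and $F_3$. This loss is harmless in the open range \eqref{rrange}.

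Several ingredients have predecessors. Bellman functions for entangled forms are due to Kova\v{c} \cite{kovac:bf}, and telescoping with Gaussians is due to Durcik \cite{durcik:4}. Localization to trees follows \cite{kovac:tp,durcik:p,dst}. A non-polynomial matrix energy evolving under the heat flow appears in OpenAI's proof \cite{openai} of the $\Le^3$ bound for the triangular Hilbert transform. The convexity computations are modelled on the operator Schwarz inequality of Lieb and Ruskai \cite{lr} and on the joint convexity of relative entropy \cite{lindblad}. The proofs below use only textbook facts and do not rely on these papers.

We do not decide whether \eqref{sparse} persists on the whole boundary of \eqref{rrange}, and we do not study weak type estimates on the boundary of \eqref{oprange}.

\section{Decomposition of the symbol}\label{sec:symbol}

Let $g(x):=(2\pi)^{-1/2}e^{-x^2/2}$ and $h:=g'$, and write $g_t(x):=t^{-1}g(x/t)$, $h_t(x):=t^{-1}h(x/t)$. We equip $\R^3_+:=\R^2\times(0,\infty)$, with points $(z,t)=(z_1,z_2,t)$, with the measure $d\nu:=dz\,dt/t$. Put
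\[
D_{F,G}(x,x';q,t):=\int_\R F(x,y)G(x',y)h_t(q-y)\,dy .
\]
For $b\in\R$ define a function $\theta_b=\theta_b(F_1,F_2,F_3,F_4)$ on $\R^3_+$ by
\begin{multline*}
\theta_b(z,t):=\int_{\R^2}\big|D_{F_1,F_2}(x,x';z_2,t)\,D_{F_4,F_3}(x,x';z_2+bt,t)\big|\\
g_t(z_1-x)g_t(z_1-x')\,dxdx'.
\end{multline*}
It is sublinear in each $F_j$. Interchanging $x$ and $x'$ shows that
\begin{equation}\label{swap}
\theta_b(F_1,F_2,F_3,F_4)=\theta_b(F_2,F_1,F_4,F_3).
\end{equation}
A \emph{step function} is a finite real linear combination of characteristic functions of bounded rectangles with sides parallel to the axes. In this section we reduce \eqref{sparse} to the following estimate.

\begin{proposition}\label{prop:model}
Under \eqref{rrange}, all step functions $F_j$ and all $b\in\R$ satisfy
\[
\int_{\R^3_+}\theta_b\,d\nu\lesssim_r(1+|b|)^{44}\,\|\M_r(F_1,F_2,F_3,F_4)\|_{\Le^1}.
\]
\end{proposition}

A real Schwartz function $F$ is a pointwise limit of step functions dominated by $|F|$. By dominated convergence in $D_{F,G}$ and Fatou's lemma, the proposition extends to real Schwartz functions. It also suffices to prove \eqref{sparse} for real functions.

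Fix a smooth radial $\vartheta\geq0$, supported in $1/2\leq|\zeta|\leq2$, with $\int_0^\infty\vartheta(t\zeta)\,dt/t=1$ for $\zeta\neq0$. For $\zeta=(\xi,\eta)$ let
\[
\Gamma(\zeta):=\widehat g(\xi)^2|\widehat h(\eta)|^2+|\widehat h(\xi)|^2\widehat g(\eta)^2=4\pi^2|\zeta|^2e^{-4\pi^2|\zeta|^2},
\]
and define $\mu_t$ by $\widehat{\mu_t}(\zeta):=m(\zeta/t)\vartheta(\zeta)/\Gamma(\zeta)$. By \eqref{symbol} we have $|\mu_t(a,b)|\lesssim(1+|a|+|b|)^{-60}$ uniformly in $t$, and
\[
m(\zeta)=\int_0^\infty\int_{\R^2}\mu_t(a,b)\,e^{-2\pi it(a\xi+b\eta)}\,\Gamma(t\zeta)\,dadb\,\frac{dt}t .
\]
The two summands of $\Gamma$ are exchanged by transposing the variables. This interchanges the roles of $F_2$ and $F_4$ and preserves \eqref{rrange}, so we consider only the first summand. For fixed $a,b,t$, the form with multiplier $e^{-2\pi it(a\xi+b\eta)}\widehat g(t\xi)^2|\widehat h(t\eta)|^2$ equals
\begin{multline}\label{piece}
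\int_{\R^4}D_{F_1,F_2}(x,x';z_2,t)\,D_{F_4,F_3}(x,x';z_2+bt,t)\\
g_t(z_1-x)g_t(z_1+at-x')\,dxdx'dz .
\end{multline}

Let $\lambda:=(1+a^2)^{1/2}$. The inequality $s^2\leq\lambda^2((s+a)^2+1)$ shows that both $g_t(s)$ and $g_t(s+at)$ are $\lesssim\lambda g_{\lambda t}(s)$. Put $F_j^\lambda(x,y):=F_j(\lambda x,y)$ and rescale $x,x',z_1$ by $\lambda$. The integral of the modulus of \eqref{piece} against $dt/t$ is then
\[
\lesssim\lambda^3\int_{\R^3_+}\theta_b(F_1^\lambda,F_2^\lambda,F_3^\lambda,F_4^\lambda)\,d\nu .
\]
A rectangle of eccentricity $\lambda$ lies in a square of $\lambda$ times its area, so
\[
\M_r(F_1^\lambda,\dots,F_4^\lambda)(x,y)\leq\lambda^4\M_r(F_1,\dots,F_4)(\lambda x,y).
\]
Proposition \ref{prop:model} thus gives the bound $C_r\lambda^6(1+|b|)^{44}\|\M_r(F_1,\dots,F_4)\|_{\Le^1}$. This is integrable against $(1+|a|+|b|)^{-60}\,dadb$, and \eqref{sparse} follows.

\section{A Bellman function}\label{sec:bellman}

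This section concerns real $n\times n$ matrices, and no constant depends on $n$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert-Schmidt norm. Let $M\geq5$ and $\ell:=\log M$, and fix matrices $W,F,G$ with
\[
1\leq W_{ij}\leq M,\qquad |F_{ij}|\leq\tfrac12W_{ij},\qquad |G_{ij}|\leq1.
\]
For $\alpha,\beta\in(0,\infty)^n$ put
\[
u:=W\beta,\qquad v:=W^T\alpha,\qquad w:=\sum_{i,j}\alpha_iW_{ij}\beta_j .
\]
Call $(\alpha,\beta)$ \emph{admissible} if $\sum_i\alpha_i=\sum_j\beta_j=1$ and $w\leq5$. In that case $1\leq u_i,v_j\leq M$. Given directions $\dot\alpha,\dot\beta\in\R^n$, let $\dot u:=W\dot\beta$, $\dot v:=W^T\dot\alpha$ and
\[
I_\alpha:=\sum_j\beta_j\frac{\dot v_j^2}{v_j},\qquad
I_\beta:=\sum_i\alpha_i\frac{\dot u_i^2}{u_i},\qquad
S:=\sum_{i,k}\alpha_i\alpha_k\frac{u_k}{u_i}\Big(\sum_jF_{ij}G_{kj}\dot\beta_j\Big)^2 .
\]
We write $\partial_\alpha^2E$ and $\partial_\beta^2E$ for the second derivatives at $\tau=0$ of $E(\alpha+\tau\dot\alpha,\beta)$ and $E(\alpha,\beta+\tau\dot\beta)$, respectively.

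\begin{lemma}\label{lemma:bellman}
There is a smooth function $E$ on $(0,\infty)^n\times(0,\infty)^n$ such that, at every admissible point and for all directions $\dot\alpha,\dot\beta$,
\[
|E|\lesssim\ell^9\qquad\text{and}\qquad \partial_\alpha^2E+\partial_\beta^2E\geq S+I_\beta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: normalization.} Let $e_i:=(\alpha_iu_i)^{1/2}$ and $f_j:=(\beta_jv_j)^{1/2}$, so that $|e|^2=|f|^2=w$. Define
\[
A_{ij}:=\Big(\frac{\alpha_i}{u_i}\Big)^{1/2}F_{ij}\Big(\frac{\beta_j}{v_j}\Big)^{1/2},\qquad B_{ij}:=e_iG_{ij}f_j .
\]
Then
\begin{equation}\label{schur}
\sum_j|A_{ij}|f_j\leq\tfrac12e_i,\qquad \sum_i|A_{ij}|e_i\leq\tfrac12f_j ,
\end{equation}
so Schur's test gives $\|A\|\leq1/2$ for all $\alpha,\beta$. For $0\leq s\leq1$ put
\begin{gather*}
X:=A^TA,\qquad Y:=B^TB,\qquad R:=AA^T,\qquad N:=AB^T,\\
K:=(1-sX)^{-1},\qquad \wt K:=(1-sR)^{-1}.
\end{gather*}
The spectra of $K$ and $\wt K$ lie in $[1,4/3]$.

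From now on all estimates are made at an admissible point. There we have $|A_{ij}|\leq Me_if_j$ and $|B_{ij}|\leq e_if_j$. Applying \eqref{schur} to each term of the Neumann series, we also get
\[
|(BK)_{ij}|\leq\tfrac43e_if_j,\qquad |(\wt KN)_{ik}|\leq e_ie_k .
\]
Let $\sigma:=\diag(\dot v_j/v_j)$, $\rho:=\diag(\dot u_i/u_i)$ and $\varepsilon:=M^{-2}$. Since $I_\alpha=\sum_jf_j^2\sigma_{jj}^2$ and $I_\beta=\sum_ie_i^2\rho_{ii}^2$, these entrywise bounds imply $\|B\|_2\leq5$, $\varepsilon\|A\|_2^2\leq25$ and
\begin{equation}\label{fisher}
\begin{aligned}
\varepsilon\|A\sigma\|_2^2+\|B\sigma\|_2^2+\|BK\sigma\|_2^2&\lesssim I_\alpha,\\
\varepsilon\|\rho A\|_2^2+\|\rho B\|_2^2+\|\rho\wt KN\|_2^2+\|\wt KN\rho\|_2^2&\lesssim I_\beta .
\end{aligned}
\end{equation}

Next, put
\begin{align*}
X_1&:=A^T\diag(\dot\alpha_i/\alpha_i)A,& Y_1&:=B^T\diag(\dot\alpha_i/\alpha_i)B,\\
R_1&:=A\diag(\dot\beta_j/\beta_j)A^T,& N_1&:=A\diag(\dot\beta_j/\beta_j)B^T,
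\end{align*}
and note that $S=\|N_1\|_2^2$. When $\alpha$ is replaced by $\alpha+\tau\dot\alpha$, the vector $u$ does not change and $v$ is multiplied by $\sigma_\tau:=1+\tau\sigma$. Hence
\begin{equation}\label{aline}
X(\tau)=\sigma_\tau^{-1/2}(X+\tau X_1)\sigma_\tau^{-1/2},\qquad Y(\tau)=\sigma_\tau^{1/2}(Y+\tau Y_1)\sigma_\tau^{1/2}.
\end{equation}
Similarly, when $\beta$ is replaced by $\beta+\tau\dot\beta$, we have with $\rho_\tau:=1+\tau\rho$
\begin{equation}\label{bline}
R(\tau)=\rho_\tau^{-1/2}(R+\tau R_1)\rho_\tau^{-1/2},\qquad N(\tau)=\rho_\tau^{-1/2}(N+\tau N_1)\rho_\tau^{1/2}.
\end{equation}

\emph{Step 2: two elementary terms.} The function
\[
E_0:=\sum_i\alpha_iu_i\log u_i+\sum_j\beta_jv_j\log v_j
\]
satisfies $0\leq E_0\leq10\ell$ and
\begin{equation}\label{E0}
\partial_\alpha^2E_0=I_\alpha,\qquad\partial_\beta^2E_0=I_\beta .
\end{equation}
Let $E_1:=\varepsilon\|X\|_2^2=\varepsilon\|R\|_2^2$, so that $0\leq E_1\lesssim1$. For real $x,x_1,c,c'$, the second derivative at $0$ of $(x+\tau x_1)^2/((1+\tau c)(1+\tau c'))$ is
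\[
2x_1^2-4xx_1(c+c')+2x^2(c^2+cc'+c'^2)\geq x_1^2-8x^2(c^2+c'^2).
\]
Apply this to the entries of $X(\tau)$ and $R(\tau)$. Since $\|X\sigma\|_2\leq\|A\sigma\|_2$ and $\|\rho R\|_2\leq\|\rho A\|_2$, we obtain from \eqref{fisher}
\begin{equation}\label{E1}
\partial_\alpha^2E_1\geq\varepsilon\|X_1\|_2^2-CI_\alpha,\qquad\partial_\beta^2E_1\geq\varepsilon\|R_1\|_2^2-CI_\beta .
\end{equation}

\emph{Step 3: a matrix entropy.} Let $\varphi(\lambda):=\int_0^\lambda\log(1+x/\varepsilon)\,dx$, which is analytic on $(-\varepsilon,\infty)$, and let
\[
E_2:=\tr\varphi(B^TB)=\tr\varphi(BB^T).
\]
The eigenvalues $\lambda_j$ of $Y$ lie in $[0,25]$. Therefore
\begin{equation}\label{phibounds}
0\leq\varphi'(\lambda_j)\lesssim\ell,\qquad\varepsilon\varphi'(\lambda_j)\leq\lambda_j,\qquad 0\leq E_2\lesssim\ell .
\end{equation}
In this step only, matrix entries refer to an orthonormal eigenbasis of $Y$. Put
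\[
d_{jk}:=\varepsilon+\lambda_j+\lambda_k,\qquad J:=\sum_{j,k}\frac{(Y_1)_{jk}^2}{d_{jk}} .
\]
By the Cauchy-Schwarz inequality, every symmetric matrix $\Omega$ satisfies
\begin{equation}\label{dual}
|\tr(Y_1\Omega)|\leq J^{1/2}\big(\varepsilon\|\Omega\|_2^2+2\|\Omega B^T\|_2^2\big)^{1/2}.
\end{equation}
The Daleckii-Krein formula \cite[Chapter V]{bhatia} gives
\begin{equation}\label{dk}
\partial_\alpha^2E_2=\sum_{j,k}\frac{\varphi'(\lambda_j)-\varphi'(\lambda_k)}{\lambda_j-\lambda_k}(Y'_{jk})^2+\tr\big(\varphi'(Y)Y''\big),
\end{equation}
where the quotient means $\varphi''(\lambda_j)$ if $\lambda_j=\lambda_k$. By \eqref{aline},
\[
Y'=Y_1+\tfrac12(\sigma Y+Y\sigma),\qquad Y''=\sigma Y_1+Y_1\sigma+\tfrac12\sigma Y\sigma-\tfrac14(\sigma^2Y+Y\sigma^2).
\]
We will use that $\sum_{j,k}(\lambda_j+\lambda_k)\sigma_{jk}^2=2\|B\sigma\|_2^2\lesssim I_\alpha$.

Since $\varphi''(\lambda)=1/(\varepsilon+\lambda)$, the quotient in \eqref{dk} is at least $1/d_{jk}$. As $Y'_{jk}=(Y_1)_{jk}+\frac12(\lambda_j+\lambda_k)\sigma_{jk}$, the sum in \eqref{dk} is at least $J/2-CI_\alpha$. In the trace in \eqref{dk}, the term with $\sigma Y\sigma$ is non-negative, and the term with $\sigma^2Y+Y\sigma^2$ is $O(\ell I_\alpha)$. The modulus of the remaining term is
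\[
\Big|\sum_{j,k}\big(\varphi'(\lambda_j)+\varphi'(\lambda_k)\big)\sigma_{jk}(Y_1)_{jk}\Big|\leq\frac J4+\sum_{j,k}d_{jk}\big(\varphi'(\lambda_j)+\varphi'(\lambda_k)\big)^2\sigma_{jk}^2 .
\]
By \eqref{phibounds}, the coefficient of $\sigma_{jk}^2$ is $\lesssim\ell^2(\lambda_j+\lambda_k)$. This proves the first of the inequalities
\begin{equation}\label{E2}
\partial_\alpha^2E_2\geq\tfrac14J-C\ell^2I_\alpha,\qquad\partial_\beta^2E_2\geq-C\ell^2I_\beta .
\end{equation}
The second follows from the same computation for $BB^T$, after dropping the non-negative analogue of $J$.

\emph{Step 4: the resolvent.} Since $K-1=sA^T\wt KA$, we can define
\[
E_3^s:=\tr\big(Y(K-1)\big)=s\tr\big(N^T\wt KN\big),\qquad E_3:=\int_0^1E_3^s\,ds .
\]
Clearly $0\leq E_3\lesssim1$. Suppose that $P,U,\Sigma$ are matrices depending affinely on $\tau$, with $\Sigma$ symmetric and invertible, and put $V:=U'-\Sigma'\Sigma^{-1}U$. Direct differentiation gives
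\[
(U^T\Sigma^{-1}U)'=U'^T\Sigma^{-1}U+U^T\Sigma^{-1}V,\qquad (U^T\Sigma^{-1}U)''=2V^T\Sigma^{-1}V,
\]
and hence
\begin{equation}\label{schwarz}
\big(\tr PU^T\Sigma^{-1}U\big)''=2\tr\big(PV^T\Sigma^{-1}V\big)+2\tr\big(P'(U'^T\Sigma^{-1}U+U^T\Sigma^{-1}V)\big).
\end{equation}

First vary $\alpha$. By \eqref{aline} and the first expression for $E_3^s$,
\[
E_3^s(\tau)=\tr\big((Y+\tau Y_1)\sigma_\tau\Sigma^{-1}\sigma_\tau\big)-\tr\big((Y+\tau Y_1)\sigma_\tau\big),
\]
where $\Sigma:=\sigma_\tau-s(X+\tau X_1)$. At $\tau=0$ we have $\Sigma^{-1}=K$ and $V=\sigma-(\sigma-sX_1)K$. So \eqref{schwarz} gives
\[
\partial_\alpha^2E_3^s=2\|K^{1/2}VB^T\|_2^2+2\tr(Y_1\Omega),
\]
where
\[
\Omega:=\sigma(K-1)+KV=sKX_1K-(K-1)\sigma(K-1).
\]
The second expression shows that $\Omega$ is symmetric. Together with $K-1=sKA^TA$ and \eqref{fisher}, it also shows that $\varepsilon\|\Omega\|_2^2\lesssim\varepsilon\|X_1\|_2^2+I_\alpha$. The first expression and \eqref{fisher} show that $\|\Omega B^T\|_2^2\lesssim I_\alpha+\|VB^T\|_2^2$. By \eqref{dual},
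\[
\partial_\alpha^2E_3^s\geq2\|VB^T\|_2^2-CJ^{1/2}\big(\varepsilon\|X_1\|_2^2+I_\alpha+\|VB^T\|_2^2\big)^{1/2}.
\]
Absorbing $\|VB^T\|_2$ into the first term and integrating in $s$, we get
\begin{equation}\label{E3a}
\partial_\alpha^2E_3\geq-C\big(J+\varepsilon\|X_1\|_2^2+I_\alpha\big).
\end{equation}

Now vary $\beta$. By \eqref{bline} and the second expression for $E_3^s$,
\[
E_3^s(\tau)=s\tr\big(\rho_\tau(N+\tau N_1)^T\Sigma^{-1}(N+\tau N_1)\big),\qquad\Sigma:=\rho_\tau-s(R+\tau R_1).
\]
This time, at $\tau=0$, we have $\Sigma^{-1}=\wt K$ and
\[
V=Z(s)-\rho\wt KN,\qquad\text{where}\quad Z(s):=N_1+sR_1\wt KN .
\]
By \eqref{schwarz} and \eqref{fisher},
\begin{align}
\partial_\beta^2E_3^s&=2s\|\wt K^{1/2}V\|_2^2+2s\tr\big(\rho(N_1^T\wt KN+N^T\wt KV)\big)\notag\\
&\geq2s\|V\|_2^2-CsI_\beta^{1/2}\big(\|N_1\|_2+\|V\|_2\big)\notag\\
&\geq\tfrac s2\|Z(s)\|_2^2-CI_\beta-CI_\beta^{1/2}S^{1/2}.\label{E3s}
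\end{align}

\emph{Step 5: extrapolation to $s=0$.} Every real polynomial $q$ of degree at most $d$, where $d\geq1$, satisfies
\begin{equation}\label{markov}
q(0)^2\leq128\,d^4\int_0^1q(s)^2\,s\,ds .
\end{equation}
Indeed, Markov's inequality says that $\max_{[0,1]}|q'|\leq2d^2\max_{[0,1]}|q|$. Thus $|q|$ is at least half of its maximum on a subinterval of $[0,1]$ of length $1/(4d^2)$, and \eqref{markov} follows.

We have $Z(s)=N_1+\sum_{k\geq1}s^kR_1R^{k-1}N$ and $\|R_1R^{k-1}N\|_2\lesssim4^{-k}\|R_1\|_2$. Take $d:=\lceil\ell\rceil$, so that $4^{-d}\leq\varepsilon^{1/2}$. On $[0,1]$, the matrix $Z(s)$ differs from its Taylor polynomial of degree $d$ by $O(\varepsilon^{1/2}\|R_1\|_2)$ in the norm $\|\cdot\|_2$. Applying \eqref{markov} to each entry of this polynomial gives
\[
S=\|Z(0)\|_2^2\lesssim\ell^4\Big(\int_0^1\|Z(s)\|_2^2\,s\,ds+\varepsilon\|R_1\|_2^2\Big).
\]
Integrate \eqref{E3s} in $s$, insert this bound, and apply Young's inequality to $I_\beta^{1/2}S^{1/2}$. With an absolute $c>0$ we obtain
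\begin{equation}\label{E3b}
\partial_\beta^2E_3\geq c\,\ell^{-4}S-C\varepsilon\|R_1\|_2^2-C\ell^4I_\beta .
\end{equation}

Finally, set
\[
E:=c^{-1}\ell^4\big(E_3+C_1(E_1+E_2)+C_2\ell^4E_0\big).
\]
Choose $C_1$ so large that the positive terms in \eqref{E1} and \eqref{E2} absorb the terms with $J$, $X_1$ and $R_1$ in \eqref{E3a} and \eqref{E3b}. Then choose $C_2$ so large that \eqref{E0} absorbs all multiples of $I_\alpha$ and $I_\beta$, with $I_\beta$ to spare. Both constants are absolute, and $|E|\lesssim\ell^9$.
\end{proof}

\section{Proof of Theorem \ref{thm:sparse}}\label{sec:proof}

In this section we prove Proposition \ref{prop:model}, and with it \eqref{sparse}. The last assertion of Theorem \ref{thm:sparse} is proved at the end of Section \ref{sec:lp}. Throughout, $b\in\R$ is fixed and $\kappa:=1+|b|$.

Let $t_Q$ denote the side length of a square $Q$. A \emph{tree} with top $Q_0$ is a finite non-empty family $\T$ of dyadic subsquares of a dyadic square $Q_0$ which contains, along with each $Q$, all dyadic squares between $Q$ and $Q_0$. We associate with it the region
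\[
U_\T:=\bigcup_{Q\in\T}Q\times(t_Q/2,t_Q]\subset\R^3_+ .
\]
We need a smooth cutoff to this region. It is constructed in the appendix.

\begin{lemma}\label{lemma:cutoff}
For every tree $\T$ with top $Q_0$ there is a non-negative $\chi\in C_0^\infty(\R^3_+)$ with the following properties.
\begin{enumerate}
\item[(i)] $\chi(z_1,z_2+st,t)=1$ whenever $(z,t)\in U_\T$ and $|s|\leq|b|$.
\item[(ii)] $\int|t^2\Delta_z\chi+t\partial_t\chi|\,d\nu\lesssim\kappa^2|Q_0|$.
\item[(iii)] For each $(z,t)\in\supp\chi$ there is $Q\in\T$ with $t/2\leq t_Q\leq9t$ and $\dist(z,Q)\leq9\kappa t$.
\end{enumerate}
\end{lemma}

In the next two lemmas $\T$, $Q_0$ and $\chi$ are as above, the $F_j$ are step functions, and
\[
\G F(z,t):=\int_{\R^2}F(x,y)g_t(z_1-x)g_t(z_2-y)\,dxdy .
\]

\begin{lemma}\label{lemma:log}
Suppose that $|F_1|,|F_3|\leq M_0$ for some $M_0\geq1$, and that $|F_2|,|F_4|\leq1$. Suppose also that $\G|F_1|,\G|F_3|\leq1$ on $\supp\chi$. Then
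\[
\int_{U_\T}\theta_b\,d\nu\lesssim\kappa^4\log^{10}(5M_0)\,|Q_0| .
\]
\end{lemma}

\begin{proof}
Let $W:=1+2|F_1|+2|F_3|$, $M:=5M_0$ and $\ell:=\log M$. Partition $\R$ into intervals $J_1,\dots,J_n$, two of them unbounded, such that the four functions are constant almost everywhere on each $J_i\times J_k$. Then they and $W$ can be regarded as $n\times n$ matrices. Put
\[
\alpha_i:=\int_{J_i}g_t(z_1-x)\,dx,\qquad\beta_k:=\int_{J_k}g_t(z_2-y)\,dy,
\]
and let $\dot\alpha:=t\partial_{z_1}\alpha$, $\dot\beta:=t\partial_{z_2}\beta$. Thus $\dot\beta_k=\int_{J_k}h_t(z_2-y)\,dy$. On $\supp\chi$ the pair $(\alpha,\beta)$ is admissible, because $w=\G W\leq5$.

Let $(F,G)$ be either $(F_1,F_2)$ or $(F_3,F_4)$, and write
\[
u(x;q,t):=\int_\R W(x,y)g_t(q-y)\,dy .
\]
The quantities $S$ and $I_\beta$ from Section \ref{sec:bellman} become
\begin{align*}
S_{F,G}(z,t)&:=\int_{\R^2}D_{F,G}(x,x';z_2,t)^2\,\frac{u(x';z_2,t)}{u(x;z_2,t)}\,g_t(z_1-x)g_t(z_1-x')\,dxdx',\\
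I(z,t)&:=\int_\R\frac{(t\partial_{z_2}u(x;z_2,t))^2}{u(x;z_2,t)}\,g_t(z_1-x)\,dx .
\end{align*}
Let $E$ be given by Lemma \ref{lemma:bellman}. The heat equation $t\partial_tg_t=t^2\partial_x^2g_t$ and the chain rule yield, on $\supp\chi$,
\[
(t^2\Delta_z-t\partial_t)\big[E(\alpha,\beta)\big]=\partial_\alpha^2E+\partial_\beta^2E\geq S_{F,G}+I .
\]
Multiply by $\chi$, integrate by parts, and use $|E|\lesssim\ell^9$ and (ii). This gives
\begin{equation}\label{carleson}
\int_{\R^3_+}\chi\,\big(S_{F_1,F_2}+S_{F_3,F_4}+I\big)\,d\nu\lesssim\ell^9\kappa^2|Q_0| .
\end{equation}

It remains to compare $\theta_b$ with this integrand. The two factors in $\theta_b$ have different centers, so their weights differ. We control the discrepancy by $I$. Fix $(z,t)\in U_\T$ and abbreviate
\begin{align*}
D&:=D_{F_1,F_2}(x,x';z_2,t),& u(x)&:=u(x;z_2,t),\\
\wt D&:=D_{F_3,F_4}(x',x;z_2+bt,t),& \wt u(x)&:=u(x;z_2+bt,t).
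\end{align*}
Then $|D\wt D|$ is the first factor in the integrand defining $\theta_b(z,t)$. We have $|h_t(y)|=|y/t|g_t(y)$. Splitting the integral at $|z_2-y|=t\sqrt{2\ell}$, we find
\[
|D|\leq\int_\R W(x,y)|h_t(z_2-y)|\,dy\leq\sqrt{2\ell}\,u(x)+2Mg(\sqrt{2\ell})\lesssim\ell^{1/2}u(x).
\]
Likewise $|\wt D|\lesssim\ell^{1/2}\wt u(x')$. Put $\delta:=(u^{1/2}-\wt u^{1/2})^2$, so that $\wt u\leq2u+2\delta$ and $u\leq2\wt u+2\delta$. Then
\begin{align*}
|D\wt D|&\leq\frac12D^2\frac{\wt u(x')}{u(x)}+\frac12\wt D^2\frac{u(x)}{\wt u(x')}\\
&\leq D^2\frac{u(x')}{u(x)}+\wt D^2\frac{\wt u(x)}{\wt u(x')}+C\ell\big(u(x)\delta(x')+\wt u(x')\delta(x)\big).
\end{align*}
By (i), the integrals of $u$ and $\wt u$ against $g_t(z_1-\cdot)$ are at most $5$. By the fundamental theorem of calculus and the Cauchy-Schwarz inequality,
\[
\int_\R\delta(x)g_t(z_1-x)\,dx\leq|b|\int_{-|b|}^{|b|}I(z_1,z_2+st,t)\,ds .
\]
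Consequently,
\[
\theta_b(z,t)\leq S_{F_1,F_2}(z,t)+S_{F_3,F_4}(z_1,z_2+bt,t)+C\ell|b|\int_{-|b|}^{|b|}I(z_1,z_2+st,t)\,ds .
\]
For $|s|\leq|b|$, the map $(z,t)\mapsto(z_1,z_2+st,t)$ preserves $\nu$ and sends $U_\T$ into $\{\chi=1\}$. Integrating over $U_\T$ and using \eqref{carleson} finishes the proof.
\end{proof}

\begin{lemma}\label{lemma:tree}
Assume \eqref{rrange}. If $\G(|F_j|^{r_j})\leq1$ on $\supp\chi$ for $j=1,2,3,4$, then
\[
\int_{U_\T}\theta_b\,d\nu\lesssim_r\kappa^4|Q_0| .
\]
\end{lemma}

\begin{proof}
Write $F_j=\sum_{k\geq0}F_{j,k}$, where $F_{j,0}$ is the restriction of $F_j$ to $\{|F_j|\leq1\}$ and, for $k\geq1$, $F_{j,k}$ is its restriction to $\{2^{k-1}<|F_j|\leq2^k\}$. These are step functions, and
\[
|F_{j,k}|\leq2^k,\qquad\G|F_{j,k}|\leq2^{k-(k-1)r_j}\quad\text{on }\supp\chi .
\]
Fix $k_1,\dots,k_4\geq0$ with sum $k$. Divide $F_{j,k_j}$ by $2^{k_j-(k_j-1)r_j}$ for $j=1,3$ and by $2^{k_j}$ for $j=2,4$. Lemma \ref{lemma:log} applies with $M_0=2^{r_1k_1+r_3k_3}$. By \eqref{swap} we may also exchange the roles of the odd and the even indices. Hence
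\begin{multline*}
\int_{U_\T}\theta_b(F_{1,k_1},F_{2,k_2},F_{3,k_3},F_{4,k_4})\,d\nu\\
\lesssim_r\kappa^4|Q_0|(1+k)^{10}\,2^{k}\min\big(2^{-r_1k_1-r_3k_3},2^{-r_2k_2-r_4k_4}\big).
\end{multline*}
By \eqref{rrange} there is $\gamma\in(0,1)$ such that each of $\gamma r_1$, $\gamma r_3$, $(1-\gamma)r_2$, $(1-\gamma)r_4$ exceeds $1$. Bound the minimum by the geometric mean with weights $\gamma$ and $1-\gamma$. The result decays exponentially in $k$ and can be summed over $k_1,\dots,k_4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
We may assume that no $F_j$ vanishes almost everywhere. Let $\lambda Q$ be the concentric dilate of $Q$, and put
\[
[F_j]_Q:=\sup_{\lambda\geq1}\lambda^{-8}\langle F_j\rangle_{r_j,\lambda Q}\in(0,\infty).
\]
If $\lambda_1,\dots,\lambda_4\geq1$ have maximum $\lambda$, then $\langle F_j\rangle_{r_j,\lambda_jQ}\leq\lambda^2\langle F_j\rangle_{r_j,\lambda Q}$ and $\prod_j\lambda_j^{-8}\leq\lambda^{-8}$. Therefore
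\begin{equation}\label{tails}
\prod_{j=1}^4[F_j]_Q\leq\inf_Q\M_r(F_1,F_2,F_3,F_4).
\end{equation}

Let $\mathcal D$ be the family of dyadic squares $Q\subset[-2^n,2^n)^2$ with $2^{-n}\leq t_Q\leq2^n$. By monotone convergence, it suffices to estimate the integral of $\theta_b$ over $\bigcup_{Q\in\mathcal D}Q\times(t_Q/2,t_Q]$ uniformly in $n$. Given $Q_0\in\mathcal D$, call its \emph{successors} the maximal $Q\in\mathcal D$ with $Q\subset Q_0$ and
\[
[F_j]_Q>C_*[F_j]_{Q_0}\quad\text{for some }j .
\]
Here $C_*>2^{10}$ is an absolute constant to be chosen.

Let $Q\subset Q_0$ and $\lambda\geq1$. If $\lambda t_Q\geq t_{Q_0}$, then $\lambda Q\subset\lambda'Q_0$ with $\lambda':=2\lambda t_Q/t_{Q_0}\leq2\lambda$, and so $\lambda^{-8}\langle F_j\rangle_{r_j,\lambda Q}\leq2^{10}[F_j]_{Q_0}$. Otherwise $\lambda Q\subset2Q_0$. Each successor therefore lies in one of the four sets
\[
\big\{\M_{r_j}(F_j\mathbf 1_{2Q_0})>C_*[F_j]_{Q_0}\big\}.
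\]
By the Hardy-Littlewood weak type inequality, these sets have measure $\lesssim|Q_0|/C_*$. We choose $C_*$ so that the successors cover at most half of $Q_0$.

The squares of $\mathcal D$ which lie in $Q_0$ but in none of its successors form a tree $\T$ with top $Q_0$. Let $\chi$ be its cutoff. For $(z,t)\in\supp\chi$ take $Q\in\T$ as in (iii). The disc with center $z$ and radius $2^kt$ lies in $C2^k\kappa Q$, so
\[
\G(|F_j|^{r_j})(z,t)\lesssim\sum_{k\geq0}e^{-4^k/8}(2^k\kappa)^2\langle F_j\rangle_{r_j,C2^k\kappa Q}^{r_j}\lesssim_r\big(\kappa^{10}[F_j]_{Q_0}\big)^{r_j}.
\]
Lemma \ref{lemma:tree} and homogeneity now give
\begin{equation}\label{onetree}
\int_{U_\T}\theta_b\,d\nu\lesssim_r\kappa^{44}|Q_0|\prod_{j=1}^4[F_j]_{Q_0}.
\end{equation}

Start with the four maximal squares of $\mathcal D$ and pass to successors repeatedly. This partitions $\mathcal D$ into trees. Removing from each top $Q_0$ its successors leaves pairwise disjoint sets of measure at least $|Q_0|/2$. Summing \eqref{onetree} over the trees and using \eqref{tails} proves the proposition.
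\end{proof}

\section{Proof of Theorems \ref{thm:form} and \ref{thm:op}}\label{sec:lp}

Write $T$ for the bounded continuous function $T(F_1,F_2,F_3)$. By duality, \eqref{formest} is equivalent to \eqref{opest} with $1/p=1-1/p_4$. For this $p$, the conditions in Theorem \ref{thm:form} are equivalent to \eqref{oprange}. It therefore suffices to prove Theorem \ref{thm:op}.

\subsection*{Sufficiency}
Assume \eqref{oprange}. Then $p<\infty$ and $p_1,p_2,p_3>1$. If $p>1$, let $p_4$ be the conjugate exponent. Then $1/p_j+1/p_{j+1}<1$ for all $j$, so we can choose $1<r_j<p_j$ satisfying \eqref{rrange}. By \eqref{sparse}, H\"older's inequality and the maximal theorem,
\begin{equation}\label{holder}
|\Lambda(F_1,F_2,F_3,F_4)|\lesssim_r\prod_{j=1}^4\|\M_{r_j}F_j\|_{\Le^{p_j}}\lesssim_{r,(p_j)}\prod_{j=1}^4\|F_j\|_{\Le^{p_j}} .
\end{equation}

Now let $p\leq1$. Choose $1<r_j<p_j$ for $j=1,2,3$ with $1/r_1+1/r_2<1$ and $1/r_2+1/r_3<1$. Then take $r_4$ so large that \eqref{rrange} holds. We may assume that $F_1,F_2,F_3$ are non-zero. The function
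\[
\Phi:=\M_{(r_1,r_2,r_3)}(F_1,F_2,F_3)
\]
is positive, and it is continuous because the $F_j$ are bounded and Lipschitz. As in \eqref{holder}, $\|\Phi\|_{\Le^p}\lesssim_{r,(p_j)}\prod_{j\leq3}\|F_j\|_{\Le^{p_j}}$.

Let $F_4\in C_0^\infty(\R^2)$ satisfy $|F_4|\leq\Phi^{p-1}$. If a square $Q$ has $\Phi_Q:=\prod_{j\leq3}\langle F_j\rangle_{r_j,Q}>0$, then $\Phi\geq\Phi_Q$ on $Q$, and so $\langle F_4\rangle_{r_4,Q}\leq\Phi_Q^{p-1}$. Thus $\M_r(F_1,F_2,F_3,F_4)\leq\Phi^p$. Taking the supremum over such $F_4$ in \eqref{sparse} gives $\int|T|\Phi^{p-1}\lesssim_r\int\Phi^p$. By H\"older's inequality,
\[
\int|T|^p\leq\Big(\int|T|\Phi^{p-1}\Big)^p\Big(\int\Phi^p\Big)^{1-p}\lesssim_r\int\Phi^p ,
\]
which proves \eqref{opest}.

\subsection*{Necessity}
Suppose that \eqref{opest} holds for the symbol $m(\xi,\eta)=c(\xi+i\eta)/|(\xi,\eta)|$, where $c>0$ is small. Dilation invariance forces the first condition in \eqref{oprange}. Take $F_j(x,y)=g(\delta x)f_j(y)$, with Schwartz functions $f_j$, and let $\delta\to0$. By \eqref{operator} and dominated convergence,
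\[
T(x/\delta,y)\longrightarrow-c\,g(x)^3f_3(y)\,H(f_1f_2)(y),
\]
where $H$ is the Hilbert transform. By Fatou's lemma,
\[
\|f_3H(f_1f_2)\|_{\Le^p(\R)}\lesssim_{(p_j)}\prod_{j=1}^3\|f_j\|_{\Le^{p_j}(\R)} .
\]
Let $1/s:=1/p_1+1/p_2$. Taking the supremum over $f_3$ of norm one, we get
\[
\|H(f_1f_2)\|_{\Le^s}\lesssim_{(p_j)}\|f_1\|_{\Le^{p_1}}\|f_2\|_{\Le^{p_2}} .
\]
This fails for $s\leq1$, because $|H(g^2)(y)|$ is comparable to $1/|y|$ at infinity. It fails for $s=\infty$, because $H$ is unbounded in the supremum norm on $C_0^\infty(\R)$. This proves the second condition in \eqref{oprange}. The functions $F_j(x,y)=f_j(x)g(\delta y)$ lead in the same way to $f_1H(f_2f_3)$ and to the third condition. The proof of Theorems \ref{thm:form} and \ref{thm:op} is complete.

\begin{proof}[Proof of Corollary \ref{cor:tp}]
Apply Theorem \ref{thm:op} with $p_2=\infty$ and $F_2(z)=e^{-\pi|\delta z|^2}$. By \eqref{operator} and dominated convergence, $T(F_1,F_2,F_3)\to T(F_1,1,F_3)$ pointwise as $\delta\to0$. The claim follows from Fatou's lemma.
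\end{proof}

Finally, we prove the last assertion of Theorem \ref{thm:sparse}. If $1/r_j+1/r_{j+1}>1$, choose $p_j>r_j$ and $p_{j+1}>r_{j+1}$ with $1/p_j+1/p_{j+1}=1$, and let the other two exponents be infinite. If \eqref{sparse} held for all symbols, then \eqref{holder} would hold for these exponents, contrary to Theorem \ref{thm:form}.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lemma:cutoff}]
The function
\[
d(z):=\min_{Q\in\T}\big(t_Q+\kappa^{-1}\dist(z,Q)\big)
\]
is $1$-Lipschitz and bounded below by a positive number. Fix a smooth function $\omega\colon\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Fix also a smooth $\phi\geq0$ with integral $1$, supported in the unit disc. Write $t_0:=t_{Q_0}$ and set
\[
\chi(z,t):=\omega\Big(\frac t{t_0}\Big)\int_{\R^2}\omega\Big(\frac{d(z')}{4t}\Big)\,\phi\Big(\frac{z-z'}t\Big)\frac{dz'}{t^2} .
\]
This function is smooth, and differentiation under the integral shows that $|t^2\Delta_z\chi|+|t\partial_t\chi|\lesssim1$. The integral equals $1$ if $d(z)\leq3t$ and vanishes if $d(z)\geq9t$. In particular, $\supp\chi$ lies in the compact set where $d(z)\leq9t$ and $t\leq2t_0$.

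If $(z,t)\in Q\times(t_Q/2,t_Q]$ with $Q\in\T$, and $|s|\leq|b|$, then $t\leq t_0$ and $d(z_1,z_2+st)\leq t_Q+t\leq3t$. This proves (i).

The integrand in (ii) vanishes unless $\dist(z,Q_0)\leq18\kappa t_0$, and this set of $z$ has measure $\lesssim\kappa^2|Q_0|$. For fixed $z$ it vanishes unless
\[
t\in[t_0,2t_0]\cup[d(z)/9,d(z)/3],
\]
and this set has measure at most $\log6$ with respect to $dt/t$. This proves (ii).

If $(z,t)\in\supp\chi$, some $Q\in\T$ satisfies $t_Q\leq9t$ and $\dist(z,Q)\leq9\kappa t$. If $t_Q<t/2$, replace $Q$ by its smallest dyadic ancestor of side length at least $t/2$. This ancestor has side length less than $t$, and it belongs to $\T$ because $t_0\geq t/2$. This proves (iii).
\end{proof}

\end{document}
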